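\documentclass[11pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Ker}{Ker}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Coherent group extensions, quasi-isometries and group rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Coherence, Algebraic fibering, Quasi-isometry, Coherent group ring, $L^2$-Betti numbers}

\begin{abstract}
We prove a criterion for the coherence of split group extensions that applies in positive Euler characteristic. We deduce that coherence is not a quasi-isometry invariant, that the group ring of a coherent group can be incoherent over every non-zero commutative ring, and that a coherent group of dimension $3$ can have positive second $L^2$-Betti number. In all our coherent examples every finitely generated subgroup has a finite classifying space.
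\end{abstract}

\maketitle

\section{Introduction}

In \cite[Corollary 1.4]{KV} Kochloukova and Vidussi, building on \cite{FV} and \cite{KW}, proved the incoherence of a class of group extensions of cohomological dimension at most $3$ and positive Euler characteristic. A homological hypothesis gives an \emph{algebraic fiber}, i.e.\ a finitely generated kernel of an epimorphism to $\Z$, and the Euler characteristic prevents this fiber from being finitely presented. One would like to know whether the Euler characteristic, or the second $L^2$-Betti number $b_2^{(2)}$, obstructs coherence by itself. Fisher and S\'anchez-Peralta \cite{FS} showed that it does for finitely generated virtually RFRS groups of virtual cohomological dimension at most $2$. In that class coherence is equivalent to the vanishing of $b_2^{(2)}$, it is equivalent to the coherence of the rational group algebra, and it is a quasi-isometry invariant. We show that all three statements fail for general groups.

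Recall that a group is \emph{coherent} if its finitely generated subgroups are finitely presented, and a ring is (right) \emph{coherent} if its finitely generated right ideals are finitely presented. A group $G$ is of \emph{type $F$} if it has a finite $K(G,1)$, and we then write $\dim G$ for the least dimension of such a complex. We call $G$ \emph{locally of type $F$} if all its finitely generated subgroups are of type $F$. Such a group is torsion-free and coherent. In the terminology of \cite{KV} it is $n$-coherent and homologically $n$-coherent for every $n\geq 1$.

Our first result answers a question of Wise \cite[Section 21, Problem 35]{Wi}, recorded as open in \cite{FS}.

\begin{theorem}\label{thm:qi}
There are groups $G_-$ and $G_+$ of type $F$ that have isomorphic Cayley graphs for suitable finite generating sets, such that $G_-$ is locally of type $F$ and $G_+$ has an algebraic fiber that is not of type $FP_2(\Q)$. In particular neither coherence nor homological coherence is a quasi-isometry invariant.
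\end{theorem}

Coherence of a group and of its group ring go together for finitely generated elementary amenable groups \cite{BS}, \cite{HKKL} and, over fields of characteristic zero, for one-relator groups \cite{JL}. No general implication between the two properties was known, see \cite[Section 1]{JL}, and their equivalence is stated as an open problem in \cite{FS}. We show that they are not equivalent.

\begin{theorem}\label{thm:ring}
There is a finitely generated group $G$, locally of type $F$ and of dimension $3$, such that the group ring $RG$ is incoherent for every non-zero commutative ring $R$.
\end{theorem}

As noted in \cite{Fi}, no coherent group with $b^{(2)}_2\neq0$ was known. Moreover by \cite{FS} a virtually RFRS group of any dimension that is locally of type $F$ has $b^{(2)}_2=0$.

\begin{theorem}\label{thm:euler}
For every integer $e\geq1$ there is a finitely generated group $G$, locally of type $F$ and of dimension $3$, with $\chi(G)=e$ and $b_2^{(2)}(G)\geq e$. It can be chosen to map onto $\Z$, or to have no non-trivial finite quotient.
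\end{theorem}

The three theorems come from one construction, whose input is the following group. Actions on sets and modules are on the right. A \emph{mean} on a set is a finitely additive probability measure defined on all its subsets.

\begin{theorem}\label{thm:seed}
There is a finitely generated group $V$, locally of type $F$, of dimension $3$ and with all $L^2$-Betti numbers zero, such that every invariant mean on a $V$-set gives measure $1$ to the set of points fixed by $V$.
\end{theorem}

The last condition is the fixed point property (F) of Glasner and Monod \cite{GM}. It implies that $V$ has no non-trivial amenable quotient. We fix such a group $V$ throughout.

\begin{definition}
Let $\Gamma$ be a group and $j\geq2$. A \emph{rule} is a $j$-tuple $\tau=(\gamma_1,\dots,\gamma_j)$ of distinct non-trivial elements of $\Gamma$. A \emph{system of rules} is a sequence $\cR=(\cR_1,\dots,\cR_m)$ of finite non-empty sets of rules, all of length $j$, such that no two distinct rules in the same $\cR_p$ are left translates of each other. We put $q=\sum_p|\cR_p|$.

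A subset $S$ of a $\Gamma$-set is \emph{closed} if it contains $x$ whenever it contains $x\gamma_1,\dots,x\gamma_j$ for some rule of $\cR$. We write $\overline S$ for the smallest closed set containing $S$. The system is \emph{subcritical} if there is a constant $C$ such that $|\overline S|\leq C|S|$ for every finite subset $S$ of every $\Gamma$-set.
\end{definition}

Given non-trivial elements $y_1,\dots,y_m\in V$ and \emph{letters} $a_{p,i,l}\in V$, where $1\le p\leq m$, $1\le i\leq k$ and $1\le l\leq j$, we define
\begin{equation}\label{eq:G}
G=(\Gamma*V)\big/\langle\!\langle\, r_{p,\tau}\mid 1\le p\leq m,\ \tau\in\cR_p\,\rangle\!\rangle,
\qquad
r_{p,\tau}=y_p\prod_{i=1}^k\prod_{l=1}^j\gamma_l\,a_{p,i,l}\,\gamma_l^{-1}.
\end{equation}
Thus $G=K\rtimes\Gamma$, where $K$ is the normal closure of the image of $V$. Our criterion is the following.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be finitely generated and locally of type $F$, let $\cR$ be a subcritical system of rules, and let $y_1,\dots,y_m\in V\setminus\{1\}$. Then $k$ and the letters can be chosen so that $G$ is locally of type $F$, with $\chi(G)=\chi(\Gamma)+q-1$ and $\dim G=\max\{3,\dim\Gamma\}$. If all $L^2$-Betti numbers of $\Gamma$ vanish, then $b_2^{(2)}(G)\geq q-1$.
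\end{theorem}

\begin{remark}
1) The relators in \eqref{eq:G} are modelled on the Rips construction \cite{Ri}. The proof enlarges a subcomplex by attaching missing shells, as in the perimeter method of McCammond and Wise \cite{MW2} and its equivariant version by Mart\'inez-Pedroza and Wise \cite{MPW}. That method needs few $2$-cells at each edge, compared with the length of the relators, and this fails here. We use Theorem \ref{thm:seed} to show that few of these $2$-cells are actually attached, except at edges fixed by $V$. Subcriticality controls the exceptions.

2) Our examples have dimension $3$ or $4$. We do not settle the conjecture that a group of geometric dimension $2$ is coherent if and only if $b_2^{(2)}=0$, see \cite[Conjecture 1.1]{FS}.
\end{remark}

Theorems \ref{thm:seed} and \ref{thm:main} are proved in Section \ref{proofs}, Theorems \ref{thm:euler} and \ref{thm:ring} in Section \ref{cors}, and Theorem \ref{thm:qi} in Section \ref{qi}.

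\section{Preliminaries}

In all actions on complexes the stabilizer $G_\sigma$ of a cell $\sigma$ fixes $\sigma$ pointwise. If $G$ acts cocompactly on a contractible complex with stabilizers of type $F$, then the Borel construction \cite[Sections 6.1 and 7.3]{Geo} shows that $G$ is of type $F$ and
\begin{equation}\label{eq:borel}
\dim G\leq\max_\sigma\,(\dim\sigma+\dim G_\sigma),\qquad \chi(G)=\sum_\sigma(-1)^{\dim\sigma}\chi(G_\sigma),
\end{equation}
where $\sigma$ runs over the orbits of cells. The next lemma is standard. For coherence, part b) goes back to Karrass and Solitar \cite{KS}.

\begin{lemma}\label{lem:F}
a) Let a finitely generated group $H$ act cocompactly on a contractible complex of dimension at most $2$. If the stabilizers of edges and $2$-cells are of type $F$ and those of vertices are locally of type $F$, then $H$ is of type $F$.

b) The fundamental group of a graph of groups is locally of type $F$ if the vertex groups are locally of type $F$ and the edge groups are free abelian of finite rank.
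\end{lemma}

\begin{proof}
a) It suffices to show that each vertex stabilizer $H_v$ is finitely generated. The action on the $1$-skeleton gives a finite graph of groups, and $H$ is the quotient of its fundamental group by one relator for each orbit of $2$-cells. Write these relators, and a finite generating set of $H$, as words in the vertex groups and stable letters. Let $H_v'\leq H_v$ be generated by the incident edge groups and the elements of $H_v$ occurring in these words. Let $H'$ be the group presented in the same way with $H'_v$ in place of $H_v$. Then $H'_v$ embeds in $H'$, since it embeds in $H$, and $H=H'*_{H'_v}H_v$. As $H'$ contains generators of $H$, we get $H_v=H'_v$.

b) A finitely generated subgroup acts cocompactly on a subtree of the Bass--Serre tree, so a) applies.
\end{proof}

We use small cancellation theory in the following form.

\begin{lemma}\label{lem:sc}
Let $X$ be a simply connected $2$-complex whose $2$-cells are attached along immersed cycles of length greater than $6\ell$. Suppose that every immersed edge path of length $\ell+1$ occurs in the boundary of at most one $2$-cell, and in at most one position and direction. Then $X$ is contractible.

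Furthermore a non-empty connected subcomplex $Z$ is contractible if it contains every $2$-cell whose boundary cycle lies in $Z$ apart from a subpath of length at most $3\ell$.
\end{lemma}

\begin{proof}
Pieces have length at most $\ell$, so $X$ satisfies $C(6)$, and no attaching map is repeated or periodic. Hence $X$ has no reduced spherical diagram, and it is aspherical by \cite{Ger}.

Take a closed path in $Z$ and a disc diagram $D$ of minimal area for it in $X$, and remove all spurs. If $D$ is not a point, then by Greendlinger's lemma \cite[Theorem 9.4]{MW1} it has a $2$-cell whose boundary consists of a subpath of $\partial D$ and at most three pieces. This cell maps into $Z$, and pushing the path across it lowers the area. By induction $Z$ is simply connected. Finally $H_2(Z)\subseteq H_2(X)=0$.
\end{proof}

For a finitely generated group $\Gamma$, a $\Gamma$-set $\Omega$ has an invariant mean if and only if $\ell^2(\Omega)$ has almost invariant unit vectors, see \cite[Section 2]{GM}. This gives the following version of Kesten's criterion.

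\begin{lemma}\label{lem:kesten}
Let $\cX$ be a finite symmetric generating set of $\Gamma$ containing $1$, and let $\nu_n$ be the $n$-th convolution power of the uniform measure on $\cX$. Consider a class of $\Gamma$-sets, closed under disjoint unions, none of which has an invariant mean. There is $\theta<1$ such that for all $n$ and all finite subsets $S,S'$ of a $\Gamma$-set in the class
\[
\sum_{\gamma\in\Gamma}\nu_n(\gamma)\,|\{x\in S\mid x\gamma\in S'\}|\leq\theta^n\sqrt{|S||S'|}.
\]
\end{lemma}

\begin{proof}
The operator of averaging over $\cX$ on $\ell^2(\Omega)$ is self-adjoint with spectrum in $[-1+2/|\cX|,1]$. If its norms were not bounded away from $1$ on the class, a disjoint union of members would have almost invariant vectors.
\end{proof}

We also need three results from the literature. A group is \emph{$L^2$-acyclic} if all its $L^2$-Betti numbers vanish.

\begin{theorem}[Relative property (T), \cite{Bu}]\label{thm:T}
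Let $\Lambda$ have finite index in $SL_2(\Z)$. Every unitary representation of $\Z^2\rtimes\Lambda$ with almost invariant unit vectors has a non-zero $\Z^2$-invariant vector.
\end{theorem}

\begin{theorem}[{\cite[Theorems 6.54 and 7.2]{Lu}}]\label{thm:L2}
a) A group with an infinite abelian normal subgroup is $L^2$-acyclic.

b) Let $G$ act on a contractible $d$-dimensional complex, each stabilizer being trivial or $L^2$-acyclic. Then $b_i^{(2)}(G)=0$ for $i>d$. If all stabilizers are $L^2$-acyclic, so is $G$.

c) If $b_2^{(2)}(G)>0$, then no epimorphism $G\to\Z$ has kernel of type $FP_2(\Q)$.
\end{theorem}

\begin{theorem}[Frankl--R\"odl, \cite{FR}]\label{thm:FR}
There is $\delta<1$ such that, for all sufficiently large even $\lambda$, a subset of $\{0,1\}^{2\lambda}$ with no two points at Hamming distance exactly $\lambda$ has at most $\delta^\lambda\, 2^{2\lambda}$ elements.
\end{theorem}

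\section{Proofs}\label{proofs}

\begin{proof}[Proof of Theorem \ref{thm:seed}]
Let $A=\langle a,b\rangle\cong\Z^2$ and $A_0=\langle a,b^2\rangle$, and write $g^h=h^{-1}gh$. Let $W$ be the HNN extension of $A$ with stable letters $s,t$ normalizing $A$ and $u,c$ normalizing $A_0$, where
\[
a^s=a,\ b^s=ab;\qquad a^t=ab,\ b^t=b;\qquad a^u=a,\ (b^2)^u=ab^2;\qquad a^c=a,\ (b^2)^c=b^2.
\]
Put $z=bcb^{-1}c^{-1}$. It commutes with $a$, and by Britton's lemma $z^n\notin A$ for $n\neq0$. Hence $\langle a,z\rangle\cong\Z^2$.

Let $\mu$ be an invariant mean on a $W$-set $\Omega$. We show in three steps that $z$ fixes almost every point.

\emph{Almost every point has a finite $A$-orbit.} The set $\Omega_f$ of such points is $W$-invariant, since $W$ commensurates $A$. The matrices of $s^2$ and $t^2$ freely generate a subgroup of finite index in $SL_2(\Z)$, so Theorem \ref{thm:T} applies to $\langle A,s^2,t^2\rangle$. There is no non-zero $A$-invariant vector in $\ell^2(\Omega\setminus\Omega_f)$. Hence $\Omega\setminus\Omega_f$ has no invariant mean, and $\mu(\Omega_f)=1$.

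\emph{Almost every point has an $A$-orbit of odd size.} For $x\in\Omega_f$ and $g\in A$ let $o_x(g)$ be the $2$-adic valuation of the order of $g$ in the finite abelian group $A/\operatorname{Stab}_A(x)$. Then $o_{xh}(g^h)=o_x(g)$ whenever $h\in W$ and $g,g^h\in A$. Put $o_x=\max_{g\in A}o_x(g)$ and
\[
E=\{x\in\Omega_f\mid o_x>0\},\qquad P_g=\{x\in E\mid o_x(g)<o_x\}.
\]
For $x\in E$ the elements $g$ with $o_x(g)<o_x$ form a proper subgroup of $A$. Any two of $a,b,ab$ generate $A$, so $P_a,P_b,P_{ab}$ are disjoint. Since $P_at=P_{ab}=P_bs$, we get $\mu(P_a)\leq\mu(E)/3$.

Let $D=E\setminus P_a$. For $x\in D$ we have $o_x(b^2)<o_x(a)$, and therefore $o_x(ab^2)=o_x(a)$. On the other hand
\[
o_{xu}(ab^2)=o_x(b^2)<o_x(a)=o_{xu}(a),
\]
so $xu\in E\setminus D=P_a$. Thus $\frac23\mu(E)\leq\mu(D)\leq\mu(P_a)\leq\frac13\mu(E)$, and $\mu(E)=0$.

\emph{The element $z$ fixes almost every point.} For almost every $x$ there is an odd $n$ such that $b^n$ fixes both $x$ and $xc$. As $c$ commutes with $b^{n+1}$, we have $xbc=xb^{n+1}c=xcb^{n+1}=xcb$, i.e.\ $xz=x$.

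We now enlarge $W$. Each of the pairs $(a,s)$, $(b,t)$, $(a,u)$, $(a,c)$ is a basis of a subgroup $\Z^2$ of $W$. For each pair amalgamate a copy of the trefoil knot group along its peripheral subgroup, identifying the meridian with the first entry and the longitude with the second. Call the result $W_1$. The normal closure of $a$ in $W_1$ contains $b=a^{-1}a^t$. So it contains the four knot groups, and hence $s,t,u,c$. Thus $a$ normally generates $W_1$.

Take a second copy $W_1'$, with elements $a',z'$. In the manner of Higman \cite{Hi}, let
\[
V=W_1*_{\Z^2}W_1',\qquad\text{where } a=z'\text{ and } z=a'.
\]
Given an invariant mean on a $V$-set, the elements that fix almost every point form a normal subgroup. It contains $z=a'$ and $z'=a$, so it is all of $V$. Since $V$ is finitely generated, almost every point is fixed by $V$.

The trefoil group is an amalgam $\Z*_\Z\Z$. So $V$ is built from copies of $\Z$ and $\Z^2$ by finitely many amalgams and HNN extensions over $\Z$ and $\Z^2$. By Lemma \ref{lem:F}, Theorem \ref{thm:L2} and \eqref{eq:borel} it is locally of type $F$, $L^2$-acyclic and of dimension at most $3$. It contains the Heisenberg group $\langle A,s\rangle$, so $\dim V=3$.
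\end{proof}

We fix a finite symmetric generating set $\cY$ of $V$ with $1\notin\cY$. The next lemma supplies the letters.

\begin{lemma}\label{lem:letters}
Let $\rho>0$, let $d\geq1$ be an integer and let $E\subset V$ be finite. There is a finite set $T\subset V\setminus E$ with $T\cap T^{-1}=\emptyset$ and $|T|=kd$ for some integer $k\geq20$, such that for every finite subset $S$ of every $V$-set
\begin{equation}\label{eq:sparse}
|\{(x,a)\in S\times T\mid xa\in S\text{ and } x\text{ is not fixed by }V\}|\leq\rho\,|T||S|.
\end{equation}
\end{lemma}

\begin{proof}
Discarding the fixed points, we need only consider $V$-sets without fixed points. These have no invariant mean, so Lemma \ref{lem:kesten} applies with $\cX=\cY\cup\{1\}$. List the support of $\nu_n$ as $a_1,\dots,a_M$ in order of decreasing mass, and put $h=\sum_{i\leq M}1/i\leq1+n\log|\cX|$. The masses add up to $1$, so $\nu_n(a_r)\geq1/(rh)$ for some $r$. Hence
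\[
\sum_{i=1}^r|\{x\in S\mid xa_i\in S\}|\leq rh\theta^n|S|.
\]
Applying Lemma \ref{lem:kesten} to two singletons in the regular $V$-set gives $\nu_n(a_r)\leq\theta^n$. So $r\geq1/(h\theta^n)$, and $h\theta^n\to0$ as $n\to\infty$. Since $V$ is torsion-free, for large $n$ there is $T\subseteq\{a_1,\dots,a_r\}\setminus E$ with $T\cap T^{-1}=\emptyset$ and $|T|=kd\geq r/3$, where $k\geq20$. It satisfies \eqref{eq:sparse} once $3h\theta^n\leq\rho$.
\end{proof}

Call the letters \emph{separated} if $k\geq20$ and the $2mkj$ elements $a_{p,i,l}^{\pm1}$ are distinct from each other and from $y_1,\dots,y_m$. In that case $r_{p,\tau}$ has the cyclically reduced normal form
\[
y_p\cdot\gamma_1\cdot a_{p,1,1}\cdot(\gamma_1^{-1}\gamma_2)\cdots a_{p,1,j}\cdot(\gamma_j^{-1}\gamma_1)\cdot a_{p,2,1}\cdots a_{p,k,j}\cdot\gamma_j^{-1}
\]
in $\Gamma*V$, with $2jk+2$ syllables.

We define a $2$-complex $X$ with a left $G$-action. Its vertex set is $G/\Gamma\sqcup G/V$. Its edge set is $G$, and the edge $g$ joins $g\Gamma$ to $gV$. For each $g\in G$ and each of the $q$ relators $r$ there is a $2$-cell $(g,r)$. It is attached along the edges $g,gs_1,gs_1s_2,\dots$, where $s_1,s_2,\dots$ are the syllables of $r$. The action is free on edges and on $2$-cells.

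\begin{proposition}\label{prop:X}
Let $\Gamma$ be of type $F$, let $\cR$ be any system of rules, and let the letters be separated. Then $\Gamma$ and $V$ embed in $G$, and $X$ satisfies the hypotheses of Lemma \ref{lem:sc} with $\ell=4j$. The group $G$ is of type $F$, with $\chi(G)=\chi(\Gamma)+q-1$ and $\dim G=\max\{3,\dim\Gamma\}$. If $\Gamma$ is $L^2$-acyclic, then $b_2^{(2)}(G)\geq q-1$.
\end{proposition}

\begin{proof}
The $i$-th \emph{block} of $r_{p,\tau}$ is the subword
\[
a_{p,i,1}\cdot(\gamma_1^{-1}\gamma_2)\cdot a_{p,i,2}\cdots(\gamma_{j-1}^{-1}\gamma_j)\cdot a_{p,i,j}.
\]
Its letters determine $p$ and $i$. Its other syllables determine $\tau$ up to left translation, hence determine $\tau\in\cR_p$. So a block occurs exactly once in the cyclic words given by the relators and their inverses. A block has $2j-1$ syllables, and cyclically consecutive blocks start at most $2j+2$ syllables apart. Therefore any $4j$ cyclically consecutive syllables of a relator contain a block, and so they determine the relator, the position and the direction.

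It follows that a piece in the sense of \cite[Section V.9]{LS}, whose first and last syllables may be incomplete, has at most $4j+1$ syllables. Since $6(4j+1)<2jk+2$, the condition $C'(1/6)$ over $\Gamma*V$ holds. Thus the factors embed in $G$ by \cite[Corollary V.9.4]{LS}.

The kernel of $\Gamma*V\to G$ therefore acts freely on the Bass--Serre tree, and the quotient is the $1$-skeleton of $X$. This kernel is generated by the conjugates of the relators, so $X$ is simply connected. The attaching maps are immersions because all syllables are non-trivial in $G$. An immersed path of $4j+1$ edges spells $4j$ syllables at its interior vertices. These determine the relator, position and direction in which the path can occur, and its first edge then determines the $2$-cell.

So Lemma \ref{lem:sc} applies and $X$ is contractible. The formulas for $\chi(G)$ and $\dim G$ follow from \eqref{eq:borel}, from $\chi(V)=0$, and from the fact that $G$ contains $\Gamma$ and $V$. If $\Gamma$ is $L^2$-acyclic, Theorem \ref{thm:L2} b) gives $q-1=\chi(G)=b_2^{(2)}(G)-b_1^{(2)}(G)$.
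\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $C$ be the constant of subcriticality. Apply Lemma \ref{lem:letters} with
\[
\rho=\frac1{24\,Cqmj^2},\qquad d=mj,\qquad E=\{y_1^{\pm1},\dots,y_m^{\pm1}\},
\]
and enumerate $T$ as $\{a_{p,i,l}\}$. These letters are separated. By Proposition \ref{prop:X} it only remains to show that a finitely generated subgroup $H\leq G$ is of type $F$.

The $H$-orbits of edges of $X$ form the right $G$-set $\Omega=H\backslash G$. The $H$-orbits of $2$-cells are the pairs $(x,r)$ with $x\in\Omega$ and $r$ a relator. Since $H$ is finitely generated, there is a non-empty connected $H$-invariant subgraph $Z_0\subseteq X$ with finite quotient. Suppose that some $2$-cell is not in $Z_n$, while its boundary cycle lies in $Z_n$ apart from a subpath of length at most $12j$. Then let $Z_{n+1}$ be the union of $Z_n$ with the $H$-orbit of this closed cell. It is again connected and $H$-cocompact.

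If the process stops at $Z_n$, then $Z_n$ is contractible by Lemma \ref{lem:sc}, and $H$ is of type $F$ by Lemma \ref{lem:F} a). Let $S_n\subseteq\Omega$ be the set of orbits of edges of $Z_n$. There are at most $q|S_n|$ orbits of $2$-cells in $Z_n$, so $n\leq q|S_n|$. It therefore suffices to bound $|S_n|$ independently of $n$.

Consider an orbit $(x,r_{p,\tau})$ of $2$-cells. Let $e_{i,l}\in\Omega$ be the point obtained by applying to $x$ the part of the relator that precedes $a_{p,i,l}$. Then $e_{i,l}$ and $e_{i,l}a_{p,i,l}$ are the orbits of two consecutive boundary edges. Call $(x,r_{p,\tau})$ \emph{degenerate} if for some $i$ all the points $e_{i,1},\dots,e_{i,j}$ are fixed by $V$. Let $N_n$ be the number of non-degenerate orbits attached in the first $n$ steps.

\emph{Degenerate cells.} Suppose that $e_{i,1},\dots,e_{i,j}$ are fixed by $V$, and put $x'=e_{i,1}\gamma_1^{-1}$. From $e_{i,l+1}=e_{i,l}a_{p,i,l}\gamma_l^{-1}\gamma_{l+1}$ we get $e_{i,l}=x'\gamma_l$ for all $l$. So $x'$ is fixed by all the groups $\gamma_lV\gamma_l^{-1}$. Both $xy_p$ and $x=xr_{p,\tau}$ are obtained from $x'$ by applying elements of these groups, hence $xy_p=x=x'$. Thus the orbits of the boundary edges are $x,x\gamma_1,\dots,x\gamma_j$, and \emph{every} block passes through all of $x\gamma_1,\dots,x\gamma_j$.

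When this cell is attached, a subpath of its boundary of length at least $2jk+2-12j\geq4j+1$ is already present. This subpath contains a block, so $x\gamma_1,\dots,x\gamma_j$ are already present. The only orbit of edges that can be new is $x$, and it lies in the closure of the old ones for the action of $\Gamma$ on $\Omega$.

A non-degenerate step adds at most $12j$ orbits of edges. By induction $S_n$ lies in the closure of the union of $S_0$ with the orbits added at non-degenerate steps. Hence
\begin{equation}\label{eq:one}
|S_n|\leq C\,(|S_0|+12jN_n).
\end{equation}

\emph{Non-degenerate cells.} Take a non-degenerate orbit of $2$-cells of $Z_n$. For each $i$ there is an $l$ such that $e_{i,l}$ is not fixed by $V$. This gives $k$ distinct pairs $(e_{i,l},a_{p,i,l})$ in the set counted in \eqref{eq:sparse} for $S=S_n$. Such a pair, together with the relator, determines $x$. So each pair comes from at most $q$ orbits of $2$-cells, and
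\begin{equation}\label{eq:two}
kN_n\leq q\rho\,|T||S_n|=q\rho\, kmj\,|S_n|.
\end{equation}

By the choice of $\rho$, inequality \eqref{eq:two} says that $12jCN_n\leq|S_n|/2$. Now \eqref{eq:one} gives $|S_n|\leq2C|S_0|$.
\end{proof}

\section{Some corollaries}\label{cors}

The closure of a finite set $S_0$ is the directed union of the sets $S$ obtained from it by adding finitely many new points, one at a time, each by applying a rule to points already present. We call such an $S$ a \emph{stage} over $S_0$. To prove subcriticality it is enough to show that $|S|\leq C|S_0|$ for all stages.

\subsection{Coherent groups of positive Euler characteristic}

\begin{proof}[Proof of Theorem \ref{thm:euler}]
Let $\Gamma$ be $\Z$ or $V$, and choose $1\neq\gamma\in\Gamma$. Put $m=e+1$ and let each $\cR_p$ consist of the single rule $(\gamma,\gamma^{-1})$. In a stage over $S_0$ the points $x$ and $x\gamma$ cannot both be new, since each would have to be present before the other. So every new point lies in $S_0\gamma^{-1}$, and the system is subcritical with $C=2$. Apply Theorem \ref{thm:main} with any $y_p\neq1$. If $\Gamma=\Z$, then $G$ maps onto $\Z$. If $\Gamma=V$, then $G$ is a quotient of $V*V$, so it has no non-trivial finite quotient.
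\end{proof}

\subsection{A coherent group with incoherent group rings}

We look for rules that are subcritical on every $\Gamma$-set but spread through a whole module, where one can also take linear combinations. They come from a configuration of Kochen--Specker type. The polynomial in the next proof adapts the use of composite moduli in \cite{BBR}. For a set $I$ of vertices of a graph, $N[I]$ denotes the union of $I$ and its neighbours.

\begin{lemma}\label{lem:graph}
There are an integer $n\geq1$, a finite graph with vertex set $B\neq\emptyset$, vectors $u_b\in\Z^n$ and linear forms $f_b\colon\Z^n\to\Z$ for $b\in B$, such that

a) $f_b(u_b)=1$ for all $b$, and $f_{b'}(u_b)=0$ whenever $b$ and $b'$ are adjacent;

b) $|N[I]|\geq4n|I|$ for every independent set $I\subseteq B$.
\end{lemma}

\begin{proof}
Let $d$ be large and $\lambda=d(d-1)$. Let $B=\{0,1\}^{2\lambda}$, two points being adjacent if their Hamming distance is $\lambda$.

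If $p^e>1$ is the exact power of a prime $p$ dividing $\lambda$, then $p^e\leq d$, and $p$ does not divide $\binom{\lambda}{p^e}$ by Lucas' theorem. So the numbers $\binom\lambda1,\dots,\binom\lambda d$ have greatest common divisor $1$. Hence there are integers $c_i$ such that $P(\xi)=1+\sum_{i=1}^dc_i\binom\xi i$ vanishes at $\lambda$. Note that $P(0)=1$.

Fix $b'\in B$. The number $\binom{\operatorname{dist}(b,b')}{i}$ is the $i$-th elementary symmetric function of the numbers $|b_\kappa-b'_\kappa|$, each of which is $b_\kappa$ or $1-b_\kappa$ according to the value of $b'_\kappa$. So $P(\operatorname{dist}(b,b'))$ is an integral combination of the squarefree monomials of degree at most $d$ in the coordinates of $b$. Let $u_b\in\Z^n$ list the values of these monomials, and let $f_{b'}$ be given by the coefficients. Then a) holds, and $n\leq(2\lambda+1)^d$.

Let $J$ be an independent set of maximal size. By Theorem \ref{thm:FR} we have $|J|/|B|\leq\delta^{d(d-1)}\leq1/(4n)$ for large $d$. Let $I$ be independent and let $J'$ be a translate of $J$ in the group $(\Z/2)^{2\lambda}$. Then $I\cup(J'\setminus N[I])$ is independent, so $|I|\leq|J'\cap N[I]|$. Averaging over the translates gives $|I|\leq|N[I]|\,|J|/|B|$, which proves b).
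\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ring}]
Let $\omega=(i,\eta)$ run over $\{1,\dots,n\}\times\{\pm1\}$. Let $\Phi$ be the free group on symbols $h_{\omega,b}$ with $b\in B$, and put $\Gamma=\Phi\times\langle t\rangle$ with $t$ of infinite order. This group is locally of type $F$, with $\dim\Gamma=2$ and $\chi(\Gamma)=0$. Let $\tau_\omega$ be the rule that lists the elements $h_{\omega,b}^{-1}h_{\omega,b'}$ for all ordered pairs $(b,b')$ of adjacent vertices. For each index $p=(\omega,y)$ with $y\in\cY$, put $\cR_p=\{\tau_\omega\}$ and $y_p=y$.

\emph{The system is subcritical.} Let $S$ be a stage over $S_0$ in a $\Gamma$-set $\Omega$, and let $E_\omega\subseteq S$ be the set of points added by the rule $\tau_\omega$. For $x\in\Omega$ put $I_x=\{b\in B\mid xh_{\omega,b}\in E_\omega\}$. If $b\in I_x$ and $b'$ is adjacent to $b$, then $xh_{\omega,b'}$ was present before $xh_{\omega,b}$ was added. Hence $I_x$ is independent, and $xh_{\omega,b'}\in S$ for all $b'\in N[I_x]$. Therefore
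\[
4n|B||E_\omega|=4n\sum_{x\in\Omega}|I_x|\leq\sum_{x\in\Omega}|N[I_x]|\leq|B||S|.
\]
Summing over the $2n$ values of $\omega$ gives $|S|-|S_0|\leq|S|/2$. So Theorem \ref{thm:main} provides a group $G=K\rtimes\Gamma$, locally of type $F$ and of dimension $3$, with $\chi(G)=2n|\cY|-1>0$.

\emph{A finitely presented module.} Let $M=R[t^{\pm1}]^n$, with standard basis $e_1,\dots,e_n$. Since $\Z^n=\Z u_b\oplus\Ker f_b$, there is $g_{i,b}\in GL_n(\Z)$ that sends $u_b$ to $e_i$ and $\Ker f_b$ to the span of the other basis vectors. Let $\Delta_i$ multiply $e_i$ by $t$ and fix the other basis vectors. We let $t\in\Gamma$ act on $M$ as the scalar $t$, and $h_{(i,\eta),b}$ as $g_{i,b}\Delta_i^\eta$. For $\omega=(i,\eta)$ and adjacent $b,b'$ we have $u_b\in\Ker f_{b'}$, and so
\begin{equation}\label{eq:lower}
e_i\,h_{\omega,b}^{-1}h_{\omega,b'}=t^{-\eta}u_b\,g_{i,b'}\Delta_i^\eta=t^{-\eta}u_b\,g_{i,b'}\in t^{-\eta}R^n.
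\end{equation}
Make $M$ an $RG$-module with $K$ acting trivially. We claim that it is finitely presented.

As an $R\Gamma$-module, $M$ is presented by the generators $e_i$ and the finitely many relations that express each $e_ih_{\omega,b}^{\pm1}$ as an $R[t^{\pm1}]$-combination of them. Hence the $RG$-module
\[
M'=(M\otimes_{R\Gamma}RG)\big/\langle\, e_i\otimes(y-1)\mid 1\le i\leq n,\ y\in\cY\,\rangle
\]
is finitely presented. The natural $\Gamma$-map $\iota\colon M\to M'$ is a section of the natural $G$-map $M'\to M$.

By construction $V$ fixes $\iota(R^n)$ pointwise. Suppose that it fixes $\iota(t^sR^n)$ pointwise, and let $w=\iota(t^{s+\eta}e_i)$. By \eqref{eq:lower} we have $w\gamma\in\iota(t^sR^n)$ for each entry $\gamma$ of $\tau_{(i,\eta)}$, so $w$ is fixed by $\gamma V\gamma^{-1}$. The relators \eqref{eq:G} express every $y\in\cY$ as a product of elements of these groups. Hence $V$ fixes $w$. By induction in both directions $V$ fixes $\iota(M)$ pointwise. So $\iota(M)$ is a $G$-submodule containing the generators of $M'$, and $M'\cong M$. This proves the claim.

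\emph{The module $M$ is not of type $FP_\infty$.} Suppose that it is. A resolution of $M$ by finitely generated free $RG$-modules splits over $R$, so it stays exact modulo a maximal ideal of $R$. We may thus assume that $R$ is a field. Then $H_2(G;M)=\operatorname{Tor}_2^{RG}(M,R)$ is finite dimensional over $R$.

On the other hand, a finite $3$-dimensional $K(G,1)$ computes $H_*(G;M)$ from a complex of finitely generated free $R[t^{\pm1}]$-modules with Euler characteristic $n\chi(G)$. The module $H_0(G;M)$ is annihilated by $t-1$, so it has rank $0$. Hence $H_2(G;M)$ has rank at least $n\chi(G)>0$ over $R[t^{\pm1}]$, a contradiction.

Over a coherent ring every finitely presented module is of type $FP_\infty$. Therefore $RG$ is not coherent.
\end{proof}

\section{Applications for algebraic fibering and quasi-isometries}\label{qi}

We first construct two base groups with the same Cayley graph. One of them algebraically fibers, and for the other all invariant means are concentrated on small orbits.

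Fix $\sigma\in\cY$. For $i=1,2$ let $V_i$ be a copy of $V$, with corresponding $\sigma_i\in\cY_i$, and put $D_i=V_i\times\langle x_i\rangle\cong V\times\Z$. For $\varepsilon=\pm1$ let
\[
B_\varepsilon=\langle x_1,x_2\rangle\rtimes\langle\sigma_1,\sigma_2\rangle=\Z^2\rtimes\Z^2,\qquad x_i^{\sigma_i}=x_i,\quad x_1^{\sigma_2}=x_1^\varepsilon,\quad x_2^{\sigma_1}=x_2^\varepsilon,
\]
and define
\[
\Gamma_\varepsilon=D_1*_{C_1}B_\varepsilon*_{C_2}D_2,\qquad C_i=\langle\sigma_i,x_i\rangle\cong\Z^2.
\]
We write $\Gamma_\pm$ for $\Gamma_{\pm1}$. A finitely generated subgroup of $D_i$ is an extension of a subgroup of $\Z$ by a finitely generated subgroup of $V$, and $B_\varepsilon$ is poly-$\Z$. So by Lemma \ref{lem:F} and Theorem \ref{thm:L2} both $\Gamma_\varepsilon$ are locally of type $F$ and $L^2$-acyclic. We use the generating set $\cX=\{1,x_1^{\pm1},x_2^{\pm1}\}\cup\cY_1\cup\cY_2$ in both groups.

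Call a bijection $f$ between two of these groups, possibly equal, \emph{admissible} if
\[
f(gy)=f(g)y\quad(y\in\cY_1\cup\cY_2),\qquad f(\{gx_i,gx_i^{-1}\})=\{f(g)x_i,f(g)x_i^{-1}\}\quad(i=1,2)
\]
for all $g$. Such a bijection is an isomorphism of Cayley graphs.

\begin{lemma}\label{lem:base}
a) There is an admissible bijection $\Gamma_-\to\Gamma_+$ sending $1$ to $1$.

b) A $\Gamma_-$-set all of whose orbits have more than $4$ points has no invariant mean.

c) The epimorphism $\phi\colon\Gamma_+\to\Z$ with $\phi(x_i)=1$ and $\phi(V_i)=0$ has finitely generated kernel $N$.
\end{lemma}

\begin{proof}
a) We also use the word admissible for bijections between cosets of corresponding vertex or edge groups, imposing the conditions only for the generators that lie in these groups. An admissible bijection $gC_i\to g'C_i$ with $g\mapsto g'$ has the form $gx_i^{n}\sigma_i^{r}\mapsto g'x_i^{\eta n}\sigma_i^{r}$ for some $\eta=\pm1$. It extends to the adjacent cosets of vertex groups by
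\[
gx_i^nv\mapsto g'x_i^{\eta n}v\quad(v\in V_i),\qquad
gx_1^{n_1}x_2^{n_2}\sigma_1^{r_1}\sigma_2^{r_2}\mapsto g'x_1^{\eta n_1}x_2^{\eta n_2}\sigma_1^{r_1}\sigma_2^{r_2}.
\]
Both extensions are admissible. For the second one, note that in either $B_\varepsilon$ right multiplication by $\sigma_i$ adds $1$ to $r_i$, and right multiplication by $x_i$ adds $\pm1$ to $n_i$.

An admissible bijection between cosets of vertex groups matches the cosets of edge groups that they contain, and is admissible on each of them. So we can start with the bijection $B_{-1}\to B_{1}$ given by $g=g'=1$ and $\eta=1$, and extend it outwards along the Bass--Serre tree, one vertex at a time. This gives an isomorphism of the two trees with compatible admissible bijections of all the cosets. Their union is the required bijection.

b) Let $\Gamma_0$ be the normal closure of $V_1\cup V_2$ in $\Gamma_-$. Then $\Gamma_-/\Gamma_0\cong(\Z/2)^2$, so $\Gamma_0$ is finitely generated. Given an invariant mean, each element of $\Gamma_0$ fixes almost every point by Theorem \ref{thm:seed}. Hence $\Gamma_0$ fixes a point, whose orbit has at most $4$ elements.

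c) Put $w=x_1x_2^{-1}$ and $N'=\langle V_1,V_2,w\rangle$. The element $x_1$ centralizes $V_1$ and $w$, and conjugation by $x_1^{\pm1}$ agrees on $V_2$ with conjugation by $w^{\pm1}$. So $N'$ is normal and $\Gamma_+=N'\langle x_1\rangle$, which gives $N=N'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:qi}]
Using Lemma \ref{lem:base} a), identify both $\Gamma_\varepsilon$ with the vertex set $L$ of their common Cayley graph. Let $\cA$ be the group of admissible permutations of $L$, and let $\cA_1$ be the stabilizer of $1$. Both groups act on $L$ by left translations, as simply transitive subgroups of $\cA$. Thus $\cA=\Gamma_\varepsilon\cA_1$. The measure $\nu_n$ on $L$ depends only on the graph, so it is the same for both groups and is $\cA_1$-invariant.

\emph{The rules.} Let $\theta$ be given by Lemma \ref{lem:kesten} for the $\Gamma_-$-sets of Lemma \ref{lem:base} b). The image of $\nu_n$ under $\phi$ is the distribution of a non-constant symmetric random walk on $\Z$, so $\nu_n(N)\to0$. Fix $n\geq2$ with $\theta^n\leq1/6$ and $\nu_n(N)\leq1/3$. For $\eta=\pm1$ let $\tau_\eta$ be a tuple listing the set
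\[
\{v\in L\mid\nu_n(v)>0,\ \eta\,\phi(v)>0\}.
\]
Inversion in $\Gamma_+$ exchanges these two sets. So they have the same size $j$, and each has $\nu_n$-mass at least $1/3$. For each index $p=(\eta,y)$ with $y\in\cY$, put
\[
y_p=y,\qquad\cR_p=\{\alpha(\tau_\eta)\mid\alpha\in\cA_1\}.
\]
The sets $\cR_p$ are finite, since all entries lie in the ball of radius $n$ about $1$.

We check that this is a system of rules for both groups. Suppose that $\gamma\alpha(\tau_\eta)=\beta(\tau_\eta)$ with $\gamma\in\Gamma_\varepsilon$ and $\alpha,\beta\in\cA_1$. Then $\beta^{-1}\gamma\alpha$ fixes the entries $x_1^\eta,x_1^{2\eta}\in\Gamma_+$ of $\tau_\eta$. Being admissible, it also fixes $1$. Hence $\gamma=1$, as required.

\emph{The system is subcritical for $\Gamma_-$.} Closures are computed orbit by orbit. In an orbit with at most $4$ points we have $|\overline{S_0}|\leq4|S_0|$. In a larger orbit let $S$ be a stage over $S_0$. The entries of each rule have total $\nu_n$-mass at least $1/3$, so
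\[
\tfrac13(|S|-|S_0|)\leq\sum_\gamma\nu_n(\gamma)\,|\{x\in S\mid x\gamma\in S\}|\leq\tfrac16|S|,
\]
and $|S|\leq2|S_0|$. Thus the proof of Theorem \ref{thm:main} gives separated letters for which the group $G_-$, defined by \eqref{eq:G} with $\Gamma=\Gamma_-$, is locally of type $F$. Define $G_+$ by \eqref{eq:G} with $\Gamma=\Gamma_+$ and the same rules and letters. By Proposition \ref{prop:X} it is of type $F$ and $b_2^{(2)}(G_+)\geq q-1>0$.

\emph{The Cayley graphs agree.} The kernel of $\Gamma_\varepsilon*V\to\Gamma_\varepsilon$ is the free product of the groups $V(v)=vVv^{-1}$ for $v\in L$. Write $a(v)=vav^{-1}$, so that $\gamma\, a(v)\gamma^{-1}=a(\gamma v)$. Since $\cA=\Gamma_\varepsilon\cA_1$, the $\Gamma_\varepsilon$-conjugates of the relators are the words
\begin{equation}\label{eq:K}
y(\alpha(1))\prod_{i=1}^k\prod_{l=1}^ja_{p,i,l}(\alpha(v_l)),\qquad \alpha\in\cA,\quad p=(\eta,y),\quad\tau_\eta=(v_1,\dots,v_j).
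\end{equation}
These do not depend on $\varepsilon$. Hence $G_\varepsilon=K\rtimes\Gamma_\varepsilon$ for one and the same group $K$.

Identify $hv\in G_\varepsilon$ with $(h,v)\in K\times L$, and take the generating set $(\cX\setminus\{1\})\cup\cY$. The neighbours of $(h,v)$ are the points $(h,v')$ with $v'$ adjacent to $v$ in $L$, and the points $(h\,y(v),v)$ with $y\in\cY$. This graph does not depend on $\varepsilon$.

\emph{The group $G_+$ algebraically fibers.} Let $\psi\colon G_+\to\Z$ be the projection to $\Gamma_+$ followed by $\phi$, so that $\Ker\psi=K\rtimes N$. Let $H\leq\Ker\psi$ be generated by $N$ and the groups $V(x_1^s)$ with $|s|\leq n$. It is finitely generated by Lemma \ref{lem:base} c). As $N$ is transitive on each level set of $\phi$, the group $H$ contains $V(v)$ whenever $|\phi(v)|\leq n$.

Suppose that $|\phi(v)|>n$, and let $\eta$ be the sign of $-\phi(v)$. Take $\alpha$ in \eqref{eq:K} to be left translation by $v\in\Gamma_+$. This shows that $V(v)$ lies in the subgroup generated by the groups $V(vv_l)$. Since $0<\eta\,\phi(v_l)\leq n$, we have $|\phi(vv_l)|<|\phi(v)|$ for all $l$. By induction $H$ contains every $V(v)$, so $H=\Ker\psi$.

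Thus $\Ker\psi$ is an algebraic fiber of $G_+$. By Theorem \ref{thm:L2} c) it is not of type $FP_2(\Q)$.
\end{proof}

\begin{remark}
All our examples contain $V$, so none of them is residually finite or locally indicable. We do not know whether Theorems \ref{thm:qi}, \ref{thm:ring} and \ref{thm:euler} have analogues in either class. In particular they do not contradict the conjecture of Kochloukova and Vidussi \cite[Conjecture 4.1]{KV2} on the higher incoherence of poly-free and poly-surface groups of non-zero Euler characteristic. We also do not know whether coherence of $\Z G$ implies coherence of $G$.
\end{remark}

\end{document}
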